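\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{con}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{nt}[thm]{Notations}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rev}[thm]{Review}
\newtheorem*{remark}{Remark}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\ch}{ch}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bA}{\mathbb{A}}
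\newcommand{\bP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\xb}{{\bar x}}
\newcommand{\Xt}{\widetilde{X}}
\newcommand{\jt}{\tilde{\jmath}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\Gn}{(\mathrm{G}_n)}
\def\sn{\smallskip\noindent}

\title{Gersten's conjecture and nearby cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove a converse to the theorem of Gillet and Levine on Gersten's conjecture. Let $A$ be a ramified regular local ring at a closed point of a scheme of finite type over $\bZ$, and assume that $A/pA$ has an isolated singularity. Unless this singularity is a node of a curve, the conjecture fails, even rationally, after a purely transcendental extension of the residue field of $A$. For arbitrary singularities, we show that the conjecture forces the $i$-th nearby cycles to be pure of weight $2i$.
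\end{abstract}

\section*{Introduction}

For a noetherian ring $R$, write $\cM^q_R$ for the category of finitely generated $R$-modules supported in codimension $\geq q$. The basic question about the topological filtration on the higher $K$-theory of a regular scheme is the following. (See \cite{Ger73} and \cite[\S 7]{Qui73}, and see \cite{Moc13} for a reformulation in terms of Koszul cubes.)

\begin{con}[\bf Gersten's conjecture]
\label{con:Gersten}
If $R$ is a regular local ring, then the map $K_n(\cM^{q+1}_R)\to K_n(\cM^q_R)$ is zero for all $n,q\geq 0$.
\end{con}

\begin{remark}
The present state of Conjecture~\ref{con:Gersten} is as follows.\\
$\mathrm{(i)}$ It holds if $R$ contains a field \cite{Qui73}, \cite{Pan03}.\\
$\mathrm{(ii)}$ If $R$ is essentially smooth over a discrete valuation ring, Gillet and Levine \cite{GL87} reduced it to the case of discrete valuation rings. Skalit \cite{Ska17} extended this reduction to all unramified regular local rings.\\
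$\mathrm{(iii)}$ It is false in general. Feld \cite{Fel26} disproved the version with $\bZ/3$-coefficients for a ramified ring of dimension two. The preprints \cite{OAI26a} and \cite{OAI26b} give two rings of dimension two and residue characteristic $5$ for which it fails integrally, in degrees $5$ and $3$ respectively.
\end{remark}

\sn
So the problem is now to decide for which rings the conjecture is true. We will show that among ramified rings failure is the rule, in every dimension $\geq 2$ and every residue characteristic, and that it is caused by vanishing cycles. To separate this problem from the case of discrete valuation rings, we use the following weak form of the conjecture.

\begin{df}[\bf Weak Gersten condition]
\label{df:G}
A regular local ring $R$ of mixed characteristic $(0,p)$ {\bf satisfies $\Gn$} if\\
$\mathrm{(a)}$ the map $K_n(\cM^{q+1}_R)_{\bQ}\to K_n(\cM^q_R)_{\bQ}$ is zero for every $q\geq 1$, and\\
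$\mathrm{(b)}$ the map $K_n(\cM^1_R)_{\bQ}\to K_n(R[1/p])_{\bQ}$ is zero.
\end{df}

\sn
Conjecture~\ref{con:Gersten} for $R$ implies $\Gn$, and the argument of Gillet and Levine proves $\Gn$ unconditionally in the smooth case. (See Corollary~\ref{cor:GL}.)

\sn
Let $X$ be a regular scheme, flat and of finite type over $\bZ$. Let $x$ be a closed point of residue characteristic $p$, and put $A=\cO_{X,x}$. We write $\hat A$ for the completion of $A$. The ring
$$A(t_1,\ldots,t_N)=A[t_1,\ldots,t_N]_{\fm_A A[t_1,\ldots,t_N]}$$
has the same dimension and the same regular parameters as $A$, and its residue field is purely transcendental over that of $A$. Our first main theorem is a complete classification for isolated singularities.

\begin{thm}
\label{thm:classification}
Assume that $\dim A\geq 2$ and that $A/pA$ is regular outside its closed point. Then the following conditions are equivalent.\\
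$\mathrm{(1)}$ $A(t_1,\ldots,t_N)$ satisfies $\Gn$ for all $N$ and all $n$.\\
$\mathrm{(2)}$ For each $N$, $A(t_1,\ldots,t_N)$ satisfies $\Gn$ for all sufficiently large $n$.\\
$\mathrm{(3)}$ $A$ is unramified, or $\dim A=2$ and $A/pA$ is an ordinary double point.

\sn
If $\mathrm{(3)}$ does not hold, then there is an integer $N$ with the following property. For $R=A(t_1,\ldots,t_N)$, and also for $R=\hat A(t_1,\ldots,t_N)$, there is an integer $q\geq 0$ such that
$$K_n(\cM^{q+1}_R)_{\bQ}\to K_n(\cM^q_R)_{\bQ}$$
is non-zero for infinitely many $n$.
\end{thm}

\sn
For example, the last assertion applies at the origin of the hypersurface $p=y_1^{a_1}+\cdots+y_d^{a_d}$ whenever $d\geq 3$ and the exponents $a_i\geq 2$ are prime to $p$. The variables $t_i$ cannot be omitted from the theorem. (See Remark~\ref{rem:N=0}.)

\sn
The second main theorem requires no hypothesis on the singularity. Let $\Psi^i$ be the stalk at $x$ of the $i$-th sheaf of $\ell$-adic nearby cycles of $X$ over $\bZ_p$, where $\ell\neq p$. We say that $x$ is {\bf of toric type} if for every $i$ an open subgroup of the local Galois group acts trivially on the Tate twist $\Psi^i(i)$. Then $\Psi^i$ is pure of weight $2i$, like the $i$-th cohomology of a torus. Points of semistable reduction have this property.

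\begin{thm}[\bf See Theorems~\ref{thm:weight} and \ref{thm:surface}]
\label{thm:intro weight}
There is an integer $N$, depending only on $(X,x)$, with the following property. If $A(t_1,\ldots,t_N)$ or $\hat A(t_1,\ldots,t_N)$ satisfies $\Gn$ for all sufficiently large $n$, then $x$ is of toric type.

Conversely, if $\dim A=2$ and $x$ is of toric type, then $A(t_1,\ldots,t_N)$ satisfies $\Gn$ for all $N$ and all $n$.
\end{thm}

\begin{cor}
\label{cor:normal}
Assume that $X\otimes\bF_p$ is normal, and that Conjecture~\ref{con:Gersten} holds rationally for $\cO_{X,x}(t_1,\ldots,t_N)$ for all closed points $x$ of $X\otimes\bF_p$ and all $N$. Then the $\ell$-adic vanishing cycles of $X$ at $p$ are zero. In particular, if $X$ is proper, then $H^*(X_{\Qb},\bQ_{\ell})$ is unramified at $p$.
\end{cor}

\sn
The proof of Theorem~\ref{thm:intro weight} has three ingredients. The first is a single Milnor symbol, on the generic fibre of an auxiliary $X$-scheme $Z$, which generates all the monodromy invariant nearby cycles (Theorem~\ref{thm:generator}). The second is Borel's theorem. The product of the symbol with a Borel class of a number ring extends rationally to $Z$, because the higher $K$-groups of finite fields are torsion, and its archimedean regulator still records the cohomology class of the symbol. The third is that Gersten's conjecture bounds the Frobenius weights of the specialization of any regulator (Proposition~\ref{prop:bound}).

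\sn
The idea of multiplying a geometric class by a class from the base is already present in \cite{Fel26} and \cite{OAI26b}, where the latter class is a Bott element modulo $p$. The third ingredient is a variant of the comparison between the coniveau and Leray filtrations in \cite{BO74} and \cite{GS99}.

\sn
We do not settle the conjecture for discrete valuation rings of mixed characteristic, so the full conjecture for unramified rings remains open. For non-isolated singularities in dimension $\geq 3$, we do not know whether toric type is a sufficient condition. Our proof also does not identify the integer $q$ in Theorem~\ref{thm:classification}.

\sn
The paper is organized as follows. In section~\ref{sec:efface}, we prove an effacement theorem over a regular local base. In section~\ref{sec:sp}, we bound the weights of specialized regulators. In section~\ref{sec:symbol}, we construct the symbol mentioned above, and in section~\ref{sec:weight} we combine these results. In section~\ref{sec:sing}, we study singularities of toric type. In the final section, we prove the converse for arithmetic surfaces and deduce Theorem~\ref{thm:classification}.

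\sn
\textbf{Conventions.}

\sn
$\mathrm{(1)}$ {\bf Rings and schemes}\\
$\mathrm{(i)}$ The letters $X$, $x$, $p$ and $A$ keep the meaning above. Except in Corollary~\ref{cor:normal}, we shrink $X$ so that it is affine and integral.\\
$\mathrm{(ii)}$ $A$ is {\bf unramified} if $p\notin\fm_A^2$, or equivalently if $X$ is smooth over $\bZ$ at $x$.

\sn
$\mathrm{(2)}$ {\bf $K$-theory and sheaves of spectra}\\
$\mathrm{(i)}$ $G_n$ denotes the $K$-theory of coherent sheaves. We use localization, d\'evissage, continuity and homotopy invariance as in \cite{Qui73}. The subscript $\bQ$ on a group or a spectrum means rationalization.\\
$\mathrm{(ii)}$ We regard a complex as a spectrum, with $\pi_n=H^{-n}$. We write $\tau_{\geq n}$, $\tau_{<n}$ for homotopical truncations and $\tau^{\leq t}$ for the cohomological one.\\
$\mathrm{(iii)}$ For a closed subset $Y$ of a noetherian space of finite dimension, $\Gamma_Y$ denotes derived sections with support in $Y$. It commutes with filtered colimits, and $\pi_n\Gamma_Y(\tau_{<n}\cF)=0$ for every sheaf of spectra $\cF$.

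\sn
$\mathrm{(3)}$ {\bf Nearby cycles}\\
$\mathrm{(i)}$ We put $\Lambda=\Qb_{\ell}$ and fix an isomorphism $\Lambda\simeq\bC$. We regard $\Qb$ as a subfield of $\bC$, and fix a valuation ring $\overline V$ of $\Qb$ above $p$, with residue field $\Fb$. We also fix a point $\xb\in X(\Fb)$ above $x$.\\
$\mathrm{(ii)}$ $R\Psi$ is the restriction to $X_{\Fb}$ of the derived direct image of $\Lambda$ under $X_{\Qb}\to X_{\overline V}$, and $R\Phi$ is the cone of $\Lambda\to R\Psi$. (See \cite[XIII]{SGA7} and \cite{Del77}.) The stalks of their cohomology sheaves at $\xb$ are denoted by $\Psi^i$ and $\Phi^i$. The stabilizer of $\xb$ in the decomposition group of $\overline V$ acts on them.\\
$\mathrm{(iii)}$ The {\bf weights} of a representation are the numbers $2\log|\alpha|/\log p^f$, where $\alpha$ runs over the eigenvalues of an element inducing the geometric Frobenius of $\bF_{p^f}$.

\section{An effacement theorem for smooth local algebras}
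\label{sec:efface}

In this section we run the argument of Quillen and Gillet--Levine over a base of arbitrary dimension. (For a henselian version, see \cite[\S 3]{Ska17}.) Its main consequence is Corollary~\ref{cor:spread}, which propagates $\Gn$ from the generic point of a closed fibre to all of its points.

\begin{prop}[\bf Effacement]
\label{prop:efface}
Let $B\to R$ be a local homomorphism of regular local rings such that $R$ is a localization of a smooth $B$-algebra. Let $Z\subset\Spec R$ be a closed subscheme of codimension $\geq q+1$ which does not contain the prime $\fr=\fm_BR$. Then for all $b\in B$ and all $n$, the map
$$G_n(Z[1/b])\to K_n(\cM^q_{R[1/b]})$$
is zero.
\end{prop}

\begin{proof}[\bf Proof]
We may assume that $Z$ is not empty. Choose $f\notin\fr$ in the ideal of $Z$. Write $R=\cO_{T,w}$, where $T$ is affine and smooth over $B$, its closed fibre is integral of dimension $e$, and $f\in\cO(T)$. By \cite[\S 7, Lemma~5.12]{Qui73}, the closed fibre admits a morphism to $\bA^{e-1}$ which is smooth at $w$ and finite on $f=0$. Lift it to a morphism $T\to T_0=\bA^{e-1}_B$. Let $Z_T$ be the closure of $Z$ in $T$, and fix a class in $G_n(Z[1/b])$. After shrinking $T$ around $w$, the morphism $T\to T_0$ is smooth of relative dimension one, $Z_T$ is quasi-finite over $T_0$, and our class comes from $G_n(Z_T[1/b])$.

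Put $P=\Spec R\times_{T_0}T$, with projections $\pi:P\to\Spec R$ and $\rho:P\to T$. The diagonal $\Delta\subset P$ is a section of $\pi$, hence a Cartier divisor. Both $P$ and $\Delta$ are flat over $T$. Therefore, for every coherent sheaf $M$ on $T$, a local equation of $\Delta$ is a non-zero divisor on $\rho^*M$, and $\rho^*M|_{\Delta}=M\otimes R$.

By Zariski's main theorem, $C^{\circ}=\rho^{-1}(Z_T)$ is a dense open subscheme of a finite $R$-scheme $C$. Its generic points have codimension $\geq q+1$ in $P$, so the image $Z'$ of $C$ in $\Spec R$ has codimension $\geq q$. The subscheme $\Delta\cap C^{\circ}\simeq Z$ is closed in $C$, and its ideal is locally principal. Since $\cO(C)$ is semi-local, this ideal has a generator $g$. The element $g$ is a unit on $Y=(C\smallsetminus C^{\circ})_{\mathrm{red}}$, and units on $Y$ lift to units on $C$. So we may assume that $g|_Y=1$.

Let $s$ be a variable and put $g_s=g+s(1-g)$. The zero scheme of $g_s$ in $C\times\bA^1$ is contained in $C^{\circ}\times\bA^1$, and it is finite over $Z'\times\bA^1$. Hence
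$$\Theta(M)=\pi_*\bigl((\rho^*M)[s]/g_s\bigr)$$
defines a functor from coherent sheaves on $Z_T$ to coherent sheaves on $Z'\times\bA^1$. It is exact, because locally on $C$ one of the two coefficients of $g_s$ is a unit. The element $s-1$ acts invertibly on $\Theta(M)$. Since $g$ is a non-zero divisor on $\rho^*M$, the element $s$ is a non-zero divisor on $\Theta(M)$, and $\Theta(M)/s=M\otimes R$. By homotopy invariance, the restrictions $G_n(Z'\times\bA^1)\to G_n(Z')$ at $s=0$ and $s=1$ agree. Thus $M\mapsto M\otimes R$ induces the zero map $G_n(Z_T)\to G_n(Z')$. All the morphisms above are morphisms of $B$-schemes, so the same argument applies after inverting $b$.
\end{proof}

\begin{cor}[\bf Gillet--Levine]
\label{cor:GL}
A local ring $R$ of a smooth $\bZ_{(p)}$-algebra with residue characteristic $p$ satisfies $\Gn$ for all $n$.
\end{cor}

\begin{proof}[\bf Proof]
Apply \ref{prop:efface} with $B=\bZ_{(p)}$. A closed subset of codimension $\geq 2$ does not contain $pR$, which gives (a). The map in (b) factors through $K_n(\cM^1_{R[1/p]})_{\bQ}$. This is the colimit of the groups $G_n(Z[1/p])_{\bQ}$ for $Z$ not containing $pR$, so (b) follows by taking $b=p$.
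\end{proof}

\begin{cor}
\label{cor:spread}
Let $B$ be a regular local ring of mixed characteristic $(0,p)$, and let $\fq$ be a prime of $B[t_1,\ldots,t_N]$ above $\fm_B$. If $B(t_1,\ldots,t_N)$ satisfies $\Gn$, then so does $R=B[t_1,\ldots,t_N]_{\fq}$.
\end{cor}

\begin{proof}[\bf Proof]
Put $\fr=\fm_BR$ and $R'=R_{\fr}=B(t_1,\ldots,t_N)$.

\sn
Proof of (a): Let $\xi\in K_n(\cM^{q+1}_R)_{\bQ}$ with $q\geq 1$. By assumption, its image over $R'$ is the boundary of an element of $\bigoplus K_{n+1}(\kappa(\fp))_{\bQ}$, where $\fp$ runs over the primes of height $q$ in $R'$. This group is a direct summand of the corresponding group for $R$. Subtracting a boundary from $\xi$ does not change its image in $K_n(\cM^q_R)_{\bQ}$, so we may assume that $\xi$ vanishes over $R'$. Now $\cM^{q+1}_{R'}$ is the quotient of $\cM^{q+1}_R$ by the Serre subcategory of modules vanishing at $\fr$. Hence $\xi$ comes from $G_n(Z)_{\bQ}$ for some $Z$ as in \ref{prop:efface}, and its image is zero.

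\sn
Proof of (b): The image of an element of $K_n(\cM^1_R)_{\bQ}$ in $K_n(R[1/p])_{\bQ}$ vanishes over $R'[1/p]$. So it comes from $G_n((R/f)[1/p])_{\bQ}$ for some $f\notin\fr$, and it is zero by \ref{prop:efface}.
\end{proof}

\section{Specialization of regulators}
\label{sec:sp}

In this section we specialize regulator classes to the fibre over $x$, and we show that $\Gn$ bounds their weights. Throughout the section, $W$ is an open subscheme of $\bP^N_X$ and $Z\subset W$ is a closed subscheme of codimension $\geq c$.

\begin{df}[\bf Specialization]
\label{df:sp}
By smooth base change, the restriction to $W_{\xb}$ of the nearby cycles complex of $W$ is the constant complex $R\Psi_{\xb}$. So for $U$ \'etale over $W$ there is a functorial map
$$\spe:R\Gamma(U_{\Qb},\Lambda)\to R\Gamma(U_{\xb},\Lambda)\otimes R\Psi_{\xb}.$$
Put $H^b=H^b_{Z_{\xb}}(W_{\xb},\Lambda)$. Taking supports and K\"unneth components, we obtain maps
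$$\spe_i:H^a_{Z_{\Qb}}(W_{\Qb},\Lambda)\to H^{a-i}\otimes\Psi^i.$$
They are equivariant for the stabilizer of $\xb$ in the decomposition group.
\end{df}

\begin{df}[\bf Leray filtration]
\label{df:Leray}
Let $\cD$ be the sheaf of complexes $U\mapsto R\Gamma(U_{\xb},\Lambda)$ on the Zariski site of $W_x$. We write $F_tH^b$ for the image of
$$H^b\Gamma_{Z_x}(\tau^{\leq t}\cD)\to H^b\Gamma_{Z_x}(\cD)=H^b.$$
\end{df}

\begin{lem}
\label{lem:Leray weights}
The subspace $F_tH^b$ is stable under Frobenius and has weights $\leq 2t$.
\end{lem}

\begin{proof}[\bf Proof]
The geometric Frobenius $\varphi$ of $\kappa(x)$ acts on $\cD$, which gives stability. The $u$-th cohomology of a smooth variety has weights $\leq 2u$, by \cite[\S 3.3]{Del80} and Poincar\'e duality. So if $|\alpha|>(\#\kappa(x))^t$, then $\varphi-\alpha$ is an automorphism of the presheaves $U\mapsto H^u(U_{\xb},\Lambda)$ for $u\leq t$, and hence of $\tau^{\leq t}\cD$. It is therefore surjective on the finite dimensional space $F_tH^b$, and $\alpha$ is not an eigenvalue there.
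\end{proof}

\begin{rev}[\bf Regulators of large weight]
\label{rev:reg}
$\mathrm{(1)}$ On smooth complex varieties $Y$, Beilinson's regulator is induced by a map of presheaves of ring spectra \cite{BNT18}. If $k>\dim Y$, then the real Deligne--Beilinson complex of weight $k$ is $R\Gamma(Y(\bC),\bC/\bR(k))[-1]$. We identify $\bC/\bR(k)=\bR(k-1)$ with $\bR$ and obtain a functorial map
$$\reg_k:K(Y)_{\bQ}\to R\Gamma(Y(\bC),\bR)[2k-1].$$
$\mathrm{(2)}$ Let $\beta\in K_{2m-1}(\bC)$, and let $\alpha$ be a class in the $K$-theory of $Y$ with support in a closed subset. The regulator of $\beta$ has only one component, namely $\reg_m(\beta)\in\bR$. By multiplicativity and the description of the product in \cite[\S 3]{EV88}, for $k+m>\dim Y$ we have
$$\reg_{k+m}(\beta\cdot\alpha)=\pm\reg_m(\beta)\,\ch_k(\alpha).$$
Here $\ch_k(\alpha)$ is the weight $k$ part of the Chern character in Betti cohomology with supports, and the sign depends only on the degrees.\\
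$\mathrm{(3)}$ Let $L$ be a number field with ring of integers $O$, and let $m\geq 2$. As $\beta$ runs over $K_{2m-1}(O)$, the vectors $(\reg_m(\sigma\beta))_{\sigma}$ span the $(-1)^{m-1}$-eigenspace of complex conjugation in $\bR^{\Hom(L,\bC)}$. This is Borel's theorem \cite{Bor74}, combined with the comparison of regulators \cite{Bur02}.
\end{rev}

\sn
For a smooth $\bQ$-variety $Y$, we identify $R\Gamma(Y(\bC),\bC)$ with $R\Gamma(Y_{\Qb},\Lambda)$ by the comparison theorem. So $\reg_k$ can be composed with $\spe$.

\begin{prop}[\bf Weight bound]
\label{prop:bound}
Let $B$ be $A$ or $\hat A$, and assume that $B(t_1,\ldots,t_N)$ satisfies $\Gn$ for $\nu\leq n<\nu+c$. Let $k>\dim W_{\bQ}$ and put $a=2k-1-\nu$. Then for every $\xi\in G_{\nu}(Z)_{\bQ}$ and every $i$, we have
$$\spe_i(\reg_k\xi)\in F_{a-i-c}H^{a-i}\otimes\Psi^i.$$
\end{prop}

\begin{proof}[\bf Proof]
Let $A\to B'$ be a local homomorphism which induces an isomorphism on residue fields. Then $W_x$ is a closed subset of $W_{B'}$. Let $\cK_{B'}$ be the sheaf on $W_x$ obtained as the inverse image of the presheaf $U\mapsto K(U[1/p])_{\bQ}$ on $W_{B'}$. Its stalk at $w$ is $K(\cO_{W_{B'},w}[1/p])_{\bQ}$. Thus $\cK_{B'}$ is functorial in $B'$ and commutes with filtered colimits in $B'$. Since $G(Z)$ is the $K$-theory of $W$ with support in $Z$, the class $\xi$ defines compatible elements $\xi_{B'}\in\pi_{\nu}\Gamma_{Z_x}(\cK_{B'})$.

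\begin{claim}
There is an \'etale neighbourhood $(X',x')$ of $x$ with $\kappa(x')=\kappa(x)$ such that, for $B'=\cO_{X',x'}$, the image of $\xi_{B'}$ in $\pi_{\nu}\Gamma_{Z_x}(\tau_{<\nu+c}\cK_{B'})$ is zero.
\end{claim}

\begin{proof}[\bf Proof of claim]
We first prove the vanishing for $B'=B$. Put $\cF_0=\cK_B$. For $q\geq 1$, let $\cF_q$ be the inverse image on $W_x$ of the presheaf $U\mapsto K(\cM^q_U)_{\bQ}$ on $W_B$, where $\cM^q_U$ consists of the coherent sheaves supported in codimension $\geq q$. The local rings of $W_B$ at points of $W_x$ are of the form considered in \ref{cor:spread}. Hence each map $\cF_{q+1}\to\cF_q$ is zero on the homotopy sheaf $\pi_n$ for $\nu\leq n<\nu+c$. For these $n$, the map $\tau_{\geq n}\cF_{q+1}\to\tau_{\geq n}\cF_q$ therefore factors through $\tau_{\geq n+1}\cF_q$.

Since $B$ is flat over $X$, the subscheme $Z_B$ has codimension $\geq c$. So $\xi_B$ lifts to $\pi_{\nu}\Gamma_{Z_x}(\cF_c)$, and then to $\pi_{\nu}\Gamma_{Z_x}(\tau_{\geq\nu}\cF_c)$ by Convention (2)(iii). Applying the factorization $c$ times, we see that $\xi_B$ lifts to $\pi_{\nu}\Gamma_{Z_x}(\tau_{\geq\nu+c}\cF_0)$. This is the vanishing for $B$, and it proves the claim if $B=A$.

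Let $B=\hat A$. It is the filtered union of its local subrings $B'$ which are essentially of finite type over $A$, so the vanishing holds for one of them. By Artin approximation \cite{Art69}, there is a local $A$-homomorphism from this $B'$ to the henselization $A^h$. Hence the vanishing holds for $A^h$, and therefore for some $\cO_{X',x'}$.
\end{proof}

\sn
Take $B'$ as in the claim. Comparing stalks, we may also compute $\cK_{B'}$ as an inverse image from $W_{X'}$. Let $\lambda$ be a linear form on $\Psi^i$. Then $\lambda\circ\spe\circ\reg_k$ defines a map of sheaves $\cK_{B'}\to\cD[2k-1-i]$, which sends $\xi_{B'}$ to $\lambda(\spe_i(\reg_k\xi))$. By the claim, this class lifts to
$$\tau_{\geq\nu+c}\bigl(\cD[2k-1-i]\bigr)=(\tau^{\leq a-i-c}\cD)[2k-1-i].$$
Since $\lambda$ is arbitrary, the proposition follows.
\end{proof}

\section{A symbol which generates the nearby cycles}
\label{sec:symbol}

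In this section we construct a pair $Z\subset W$ and a symbol on $Z[1/p]$ whose specialization generates the inertia invariants of every $\Psi^i$. The scheme $Z$ is a fibre product of deformations to the normal cone over an alteration of $X$.

\begin{nt}
\label{nt:L}
Fix a number field $L\subset\Qb$ whose decomposition group at $\overline V$ fixes $\xb$. Let $O$ be its ring of integers and $I$ its inertia group at $\overline V$. Let $S$ be the spectrum of the strict henselization of $O$ inside $\overline V$, with generic point $\eta$. We put $X_S=X\times_{\bZ}S$ and write $j:X_{\eta}\to X_S$ for the inclusion. We have $(Rj_*\Lambda)_{\xb}=R\Gamma(I,R\Psi_{\xb})$. As $I$ has $\ell$-cohomological dimension one, there are exact sequences
\begin{equation}
\label{eq:Wang}
0\to(\Psi^{i-1})_I(-1)\to(R^ij_*\Lambda)_{\xb}\to(\Psi^i)^I\to 0.
\end{equation}

Apply de Jong's theorem \cite[Theorem~8.2]{dJ96} to each irreducible component of $X\otimes O$, and take the disjoint union. We obtain a proper surjective morphism $\Xt\to X\otimes O$, each component of $\Xt$ being generically finite over a component of $X\otimes O$. The scheme $\Xt$ is regular and quasi-projective over $\bZ$, and $(\Xt\otimes\bF_p)_{\mathrm{red}}$ is a strict normal crossing divisor $D_1\cup\cdots\cup D_r$.
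\end{nt}

\begin{df}[\bf The scheme $Z$ and its symbol]
\label{df:Z}
For $1\leq s\leq r$, let $\overline Z_s$ be the blow-up of $\Xt\times\bP^1$ along $D_s\times\{0\}$. Let $Z_s\subset\overline Z_s$ be the complement of the strict transforms $B_0$ and $B_{\infty}$ of $\Xt\times\{0\}$ and $\Xt\times\{\infty\}$, and let $u_s$ be the coordinate on $\bP^1$. If $f_s$ is a local equation of $D_s$, then $Z_s$ is locally the hypersurface $u_sv=f_s$ in $\bA^2_{\Xt}$. We put
$$Z=Z_1\times_{\Xt}\cdots\times_{\Xt}Z_r.$$
It is flat over $\Xt$, and $Z[1/p]=\Xt[1/p]\times\Gm^r$ with coordinates $u_1,\ldots,u_r$. Choose a closed immersion of $X$-schemes from $Z$ into an open subscheme $W$ of some $\bP^N_X$. Its codimension is $c=N-r$.

The smooth variety $Z\otimes_{\bZ}\Qb$ is the disjoint union of the varieties $Z\otimes_{O,\sigma}\Qb$ for $\sigma\in\Hom(L,\Qb)$. Let
$$z_{\sigma}\in H^{2N-r}_{Z_{\Qb}}(W_{\Qb},\Lambda(N))$$
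be the Gysin image of the cup product of the Kummer classes of $u_1,\ldots,u_r$ on $Z\otimes_{O,\sigma}\Qb$. We write $z$ for $z_{\sigma}$ when $\sigma$ is the inclusion $L\subset\Qb$. It is invariant under $\Gal(\Qb/L)$.
\end{df}

\sn
We put $W_S=W\times_{\bZ}S$, but $\Xt_S=\Xt\times_OS$ and $Z_S=Z\times_OS$. Thus $Z_S$ is a closed subscheme of $W_S$. We write $\gamma:Z_S\to\Xt_S$ and $\pi:\Xt_S\to X_S$ for the projections and $\jt:\Xt_{\eta}\to\Xt_S$ for the inclusion. The morphism $\pi$ is proper. The {\bf standard generator} of $H^1_c(\Gm,\Lambda)$ is the boundary of $1\in H^0(\{0\},\Lambda)$, and that of $H^r_c(\Gm^r,\Lambda)$ is its $r$-th external power.

\begin{lem}
\label{lem:section}
There is a morphism $\psi:R\jt_*\Lambda[-r]\to R\gamma_!\Lambda$ whose stalk at each geometric point of $\Xt_{\eta}$ is the standard generator of $H^r_c(\Gm^r,\Lambda)$.
\end{lem}

\begin{proof}[\bf Proof]
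We work over $S$. Let $j_s$ be the inclusion of the complement of $D_s$, and let $\gamma_s$ and $\bar\gamma_s$ be the projections of $Z_s$ and $\overline Z_s$ to $\Xt_S$. Let $\cE$ be the extension by zero to $\overline Z_s$ of the constant sheaf $\Lambda$ on $\overline Z_s\smallsetminus B_{\infty}$. Restriction to $B_0\simeq\Xt_S$ gives the first of the following distinguished triangles, and absolute purity \cite{Fuj02} gives the second.
$$R\bar\gamma_{s*}\cE\to\Lambda\to R\gamma_{s!}\Lambda[1],\qquad
\Lambda_{D_s}(-1)[-2]\to\Lambda\to Rj_{s*}\Lambda.$$
The exceptional divisor of $\overline Z_s$ lies over $D_s$ and is disjoint from $B_{\infty}$. So its cycle class is an element of
$$H^2_{\bar\gamma_s^{-1}(D_s)}(\overline Z_s,\cE(1))=\Hom\bigl(\Lambda_{D_s}(-1)[-2],R\bar\gamma_{s*}\cE\bigr).$$
The exceptional divisor cuts out $D_s$ on $B_0$. Hence the composite of this morphism with $R\bar\gamma_{s*}\cE\to\Lambda$ is the cycle class of $D_s$, which is the first map of the second triangle. Completing to a morphism of triangles, we get $\psi_s:Rj_{s*}\Lambda\to R\gamma_{s!}\Lambda[1]$. Outside $D_s$ it is the boundary map, that is, the standard generator.

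Finally, $\bigotimes_sRj_{s*}\Lambda\simeq R\jt_*\Lambda$ by absolute purity for a normal crossing divisor, and $\bigotimes_sR\gamma_{s!}\Lambda\simeq R\gamma_!\Lambda$ by the K\"unneth formula. We take for $\psi$ the shifted tensor product of the $\psi_s$.
\end{proof}

\sn
By Poincar\'e duality on $W_{\xb}$, the space $H^{2N-r-i}(N)$ of \ref{df:sp} is dual to $H^{r+i}_c(Z_{\xb},\Lambda)$. So we may regard $\spe_i(z)$ as a linear map from $H^{r+i}_c(Z_{\xb},\Lambda)$ to $\Psi^i$.

\begin{thm}[\bf Generation theorem]
\label{thm:generator}
For every $i$, the image of $\spe_i(z)$ is $(\Psi^i)^I$.
\end{thm}

\begin{proof}[\bf Proof]
Put $g=\pi\gamma$, and let $h:W_S\to X_S$ be the projection. It is smooth of relative dimension $N$. So for a complex $\cF$ on $X_S$, duality gives
\begin{equation}
\label{eq:duality}
H^{2N-r}_{Z_S}(W_S,h^*\cF(N))=\Hom(Rg_!\Lambda,\cF[-r]).
\end{equation}
This identification commutes with base change on $X_S$, because the trace map of $h$ does \cite[XVIII, 2.9]{SGA4}. Take $\cF=Rj_*\Lambda$. By smooth base change, the left hand side is $H^{2N-r}_{Z_{\eta}}(W_{\eta},\Lambda(N))$. The Gysin image of $u_1\cup\cdots\cup u_r$ in this group pulls back to $z$, and it corresponds to a morphism
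$$\theta:Rg_!\Lambda\to Rj_*\Lambda[-r].$$
By base change to $\xb$ in (\ref{eq:duality}), the map $\spe_i(z)$ is, up to sign, the composite
$$H^{r+i}_c(Z_{\xb},\Lambda)\to H^{r+i}_c((Z_S)_{\xb},\Lambda)\xrightarrow{\ \theta_{\xb}\ }(R^ij_*\Lambda)_{\xb}\to\Psi^i.$$
The first map is surjective, since $(Z_S)_{\xb}$ is topologically a fibre of $Z_{\xb}$ over the finite scheme $\Spec(O\otimes\Fb)$. The last map has image $(\Psi^i)^I$ by (\ref{eq:Wang}). So the theorem follows from the next claim.

\begin{claim}
The composite
$$Rj_*\Lambda[-r]\to R\pi_*R\jt_*\Lambda[-r]\xrightarrow{\ \psi\ }Rg_!\Lambda\xrightarrow{\ \theta\ }Rj_*\Lambda[-r]$$
is an isomorphism.
\end{claim}

\begin{proof}[\bf Proof of claim]
By adjunction, the endomorphism ring of $Rj_*\Lambda$ is $H^0(X_{\eta},\Lambda)$. So it suffices to evaluate the composite at one geometric point $y$ in each connected component of $X_{\eta}$. Choose $y$ in the dense open subset over which $\pi$ is finite \'etale, say of degree $e\geq 1$. Then $g$ is smooth over a neighbourhood of $y$, and $g^{-1}(y)$ consists of $e$ copies of $\Gm^r$. The first two maps send $1$ to the sum of the standard generators. By base change in (\ref{eq:duality}), $\theta_y$ is the Poincar\'e pairing with $u_1\cup\cdots\cup u_r$. It takes the same value $\pm1$ on each standard generator. Hence the composite is $\pm e\neq 0$ at $y$.
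\end{proof}

\sn
This completes the proof of the theorem.
\end{proof}

\begin{cor}
\label{cor:upper}
The space $(R^ij_*\Lambda)_{\xb}$ has weights $\leq 2i$. A power of Frobenius acts trivially on the weight zero part of $(R^ij_*\Lambda)_{\xb}(i)$.
\end{cor}

\begin{proof}[\bf Proof]
Put $E=\pi^{-1}(\xb)$. By the claim above, $(R^ij_*\Lambda)_{\xb}$ embeds equivariantly into $H^i(E,R\jt_*\Lambda)$. By absolute purity, $R^t\jt_*\Lambda$ is the direct sum of the sheaves $\Lambda_{D_J}(-t)$, where $\#J=t$ and $D_J=\bigcap_{s\in J}D_s$. Since $E$ is proper, $H^{i-t}(E\cap D_J,\Lambda)(-t)$ has weights $\leq i+t$ \cite[\S 3.3]{Del80}. This bound is less than $2i$ unless $t=i$, and $H^0(E\cap D_J,\Lambda)$ is a permutation representation.
\end{proof}

\section{A weight theorem for nearby cycles}
\label{sec:weight}

In this section we multiply the symbol of section~\ref{sec:symbol} by Borel classes and apply the weight bound~\ref{prop:bound}. This proves the first half of Theorem~\ref{thm:intro weight}.

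By Grothendieck's monodromy theorem, we can choose the field $L$ in \ref{nt:L} so that $I$ acts unipotently on every $\Psi^i$. We fix such a field, together with $Z\subset W\subset\bP^N_X$ as in \ref{df:Z}. These choices depend only on $(X,x)$.

\begin{thm}[\bf Weight theorem]
\label{thm:weight}
If $A(t_1,\ldots,t_N)$ or $\hat A(t_1,\ldots,t_N)$ satisfies $\Gn$ for all sufficiently large $n$, then $x$ is of toric type.
\end{thm}

\begin{proof}[\bf Proof]
Let $m$ be a large integer, let $\beta\in K_{2m-1}(O)$, and put $\nu=2m-1+r$. Consider the class
$$\beta\cdot\{u_1,\ldots,u_r\}\in G_{\nu}(Z[1/p]).$$
The localization sequence is linear over $K_*(O)$, so the boundary of this class in $G_{\nu-1}(Z\otimes\bF_p)$ is $\pm\beta\cdot\partial\{u_1,\ldots,u_r\}$. By d\'evissage, $K_*(O)$ acts on $G_*(Z\otimes\bF_p)$ through the $K$-theory of $(O/p)_{\mathrm{red}}$. This is a product of finite fields, and its $K$-groups of positive degree are finite. So the boundary is torsion, and our class is the restriction of some $\xi\in G_{\nu}(Z)_{\bQ}$.

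Let $\alpha_{\sigma}$ be the direct image in $W_{\bC}$ of the symbol $\{u_1,\ldots,u_r\}$ on $Z\otimes_{O,\sigma}\bC$. The lowest term of the Chern character of the symbol is $\pm u_1\cup\cdots\cup u_r$, in weight $r$. By the Riemann--Roch theorem for closed immersions \cite{Gil81}, we get $\ch_N(\alpha_{\sigma})=\pm z_{\sigma}$, once the Tate twists are trivialized. The sign does not depend on $\sigma$. Hence \ref{rev:reg}~(2) gives
$$\reg_{N+m}(\xi)=\pm\sum_{\sigma}\reg_m(\sigma\beta)\,z_{\sigma}.$$
We apply \ref{prop:bound} with $k=N+m$, $a=2N-r$ and $c=N-r$. It shows that this class belongs to the subspace
$$\spe_i^{-1}\bigl(F_{N-i}H^{2N-r-i}\otimes\Psi^i\bigr),$$
which depends neither on $m$ nor on $\beta$. By \ref{rev:reg}~(3), for two consecutive values of $m$ the vectors $(\reg_m(\sigma\beta))_{\sigma}$ span the whole of $\bR^{\Hom(L,\bC)}$. Therefore each $z_{\sigma}$ belongs to this subspace. Restoring the Tate twist, we obtain
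$$\spe_i(z)\in(F_{N-i}H^{2N-r-i})(N)\otimes\Psi^i.$$
By \ref{lem:Leray weights}, the first tensor factor has weights $\leq -2i$. The linear map $\spe_i(z)$ is equivariant and factors through the dual of this factor, so its image has weights $\geq 2i$. By \ref{thm:generator}, we conclude that $(\Psi^i)^I$ has weights $\geq 2i$.

On the other hand, $(\Psi^i)_I$ has weights $\leq 2i$, by (\ref{eq:Wang}) and \ref{cor:upper} in degree $i+1$. Let $\mathsf{N}:\Psi^i\to\Psi^i(-1)$ be the nilpotent monodromy operator. The graded pieces of the filtration of $\Psi^i$ by the kernels of the powers of $\mathsf{N}$ embed into the spaces $(\Psi^i)^I(-e)$ with $e\geq 0$. Those of the filtration by the images are quotients of the spaces $(\Psi^i)_I(e)$ with $e\geq 0$. Hence $\Psi^i$ is pure of weight $2i$, and so $\mathsf{N}=0$. Then by (\ref{eq:Wang}), $\Psi^i$ is a quotient of the weight $2i$ part of $(R^ij_*\Lambda)_{\xb}$. The theorem now follows from the second assertion of \ref{cor:upper}.
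\end{proof}

\section{Singularities of toric type}
\label{sec:sing}

In this section we show that toric type is a severe restriction on the singularities of the special fibre. The reason is that $R\Psi$ is self-dual, whereas duality turns the largest possible weights into the smallest ones. We put $d=\dim A$, so that $X_{\Fb}$ has dimension $d-1$.

\begin{prop}
\label{prop:duality}
Let $\Sigma\subset X\otimes\bF_p$ be a smooth closed subscheme of pure codimension $\delta\geq 1$ which contains $x$, and write $\epsilon:\Sigma_{\Fb}\to X_{\Fb}$ for the inclusion. Assume that $R\Phi$ is supported on $\Sigma_{\Fb}$, that the cohomology sheaves of $\epsilon^*R\Psi$ are lisse, and that $x$ is of toric type. Then\\
$\mathrm{(1)}$ The boundary map $\Phi^t\to H^{t+1}(\epsilon^!\Lambda)_{\xb}$ is injective for all $t$. In particular, inertia acts trivially on $\Phi^t$.\\
$\mathrm{(2)}$ If $\delta\geq 2$, then $\Phi^t=0$ for all $t$.
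\end{prop}

\begin{proof}[\bf Proof]
Proof of assertion $\mathrm{(1)}$: Nearby cycles commute with duality \cite[4.2]{Ill94}, and the generic fibre is smooth. So the Verdier dual of $R\Psi$ is $R\Psi(d-1)[2d-2]$. It follows that $\epsilon^!R\Psi\simeq(\epsilon^*R\Psi)^{\vee}(-\delta)[-2\delta]$, and hence
\begin{equation}
\label{eq:costalk}
H^t(\epsilon^!R\Psi)_{\xb}\simeq(\Psi^{2\delta-t})^{\vee}(-\delta).
\end{equation}
This space is pure of weight $2t-2\delta$, while $\Phi^t$ is pure of weight $2t$. Therefore, in the long exact sequence of the triangle
$$\epsilon^!\Lambda\to\epsilon^!R\Psi\to\epsilon^!R\Phi=\epsilon^*R\Phi,$$
the maps $H^t(\epsilon^!R\Psi)_{\xb}\to\Phi^t$ vanish. This gives the injectivity. Inertia acts trivially on $\epsilon^!\Lambda$, hence on $\Phi^t$.

\sn
Proof of assertion $\mathrm{(2)}$: Let $I_0$ be the inertia group of $\bQ$ at $\overline V$. The scheme $X\otimes\bZ_{(p)}^{sh}$ is regular, and $\Sigma_{\Fb}$ is a regular subscheme of codimension $\delta+1$ in it. Restrict the localization triangle for its special and generic fibres to the special fibre, and apply $\epsilon^!$. By absolute purity we obtain a triangle
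$$\Lambda(-\delta-1)[-2\delta-2]\to\epsilon^!\Lambda\to R\Gamma(I_0,\epsilon^!R\Psi).$$
Consider the stalks at $\xb$ in degree $t+1$. That of the first term is zero unless $t=2\delta+1$, and then it has weight $2t-2\delta$. That of the third term is an extension of the $I_0$-invariants of $H^{t+1}(\epsilon^!R\Psi)_{\xb}$ by the $I_0$-coinvariants of $H^t(\epsilon^!R\Psi)_{\xb}(-1)$. By (\ref{eq:costalk}), it has weight $2t+2-2\delta$. So for $\delta\geq 2$, all weights of $H^{t+1}(\epsilon^!\Lambda)_{\xb}$ are less than $2t$, and $\Phi^t=0$ by $\mathrm{(1)}$.
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{cor:normal}]
By \ref{thm:weight}, every closed point of $X\otimes\bF_p$ is of toric type. The support of $R\Phi$ lies in the singular locus of the special fibre, which has codimension $\geq 2$. Suppose that it is not empty. After shrinking $X$, it is a non-empty smooth subscheme satisfying the hypotheses of \ref{prop:duality}~$\mathrm{(2)}$ at all of its closed points. This is a contradiction. If $X$ is proper, then $R\Phi=0$ gives $H^*(X_{\Fb},\Lambda)\simeq H^*(X_{\Qb},\Lambda)$.
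\end{proof}

\begin{rev}[\bf Deligne--Milnor formula]
\label{rev:DM}
Assume that $X$ is smooth over $\bZ$ outside $x$. The {\bf Milnor number} $\mu$ is the length of $\operatorname{Ext}^1_A(\Omega^1_{A/\bZ},A)$. Write the completed strict henselization of $A$ as $W(\Fb)[[y_1,\ldots,y_d]]/(g)$, where $W(\Fb)$ is the ring of Witt vectors. Then $\mu$ is the colength in this ring of the ideal generated by the $\partial g/\partial y_i$. So $\mu=0$ if and only if $A$ is unramified. If inertia acts unipotently on the spaces $\Phi^t$, then
$$\mu=(-1)^{d-1}\sum_t(-1)^t\dim\Phi^t.$$
This was conjectured by Deligne \cite[XVI]{SGA7} and proved by Beraldo and Pippi \cite[Theorem~A]{BP22}. (The general formula, with the Swan conductor, is proved in \cite{BP24}.)
\end{rev}

\begin{cor}
\label{cor:isolated}
Assume that $d\geq 2$ and that $A/pA$ is regular outside its closed point. Then $x$ is of toric type if and only if $A$ is unramified, or $d=2$ and $A/pA$ is an ordinary double point.
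\end{cor}

\begin{proof}[\bf Proof]
If $A$ is unramified, then $R\Psi_{\xb}=\Lambda$. At an ordinary double point of a curve, $\Psi^0=\Lambda$ and $\Psi^1$ is a quadratic twist of $\Lambda(-1)$ \cite[XV]{SGA7}. So these points are of toric type.

Conversely, let $x$ be of toric type. After shrinking, $X$ is smooth over $\bZ$ outside $x$. We apply \ref{prop:duality} with $\Sigma=\{x\}$ and $\delta=d-1$. If $d\geq 3$, then all $\Phi^t$ vanish. So $\mu=0$ by \ref{rev:DM}, and $A$ is unramified.

Let $d=2$, and assume that $A$ is ramified. Let $e\geq 2$ be the multiplicity of the reduced curve $X_{\Fb}$ at $\xb$, and let $b\leq e$ be its number of branches. We have $\Phi^t=0$ for $t\geq 2$ and $H^2(\epsilon^!\Lambda)_{\xb}=\Lambda(-1)^b$. By \ref{prop:duality}~$\mathrm{(1)}$ and (\ref{eq:costalk}), there is an exact sequence
$$0\to\Phi^1\to\Lambda(-1)^b\to(\Psi^0)^{\vee}(-1)\to 0.$$
Since $\Psi^0\neq 0$ and inertia acts trivially on the $\Phi^t$, we get $\mu\leq\dim\Phi^1\leq b-1$ from \ref{rev:DM}.

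We can take $g=p-f(y_1,y_2)$, where $f\in(y_1,y_2)^e$. Both partial derivatives of $f$ have order $\geq e-1$ in a regular local ring of dimension two, so $\mu\geq(e-1)^2$. Thus $(e-1)^2\leq\mu\leq e-1$, which forces $e=2$ and $\mu=1$. This means that the quadratic part of $f$ is non-degenerate modulo $p$, so the singularity is an ordinary double point.
\end{proof}

\section{A converse for arithmetic surfaces}
\label{sec:surface}

In this section we show that in dimension two the nearby cycles are the only obstruction to $\Gn$. We then complete the proof of the classification.

\begin{thm}
\label{thm:surface}
If $\dim A=2$ and $x$ is of toric type, then $R=A(t_1,\ldots,t_N)$ satisfies $\Gn$ for all $N$ and all $n$.
\end{thm}

\begin{proof}[\bf Proof]
Proof of (a): Only $q=1$ has to be considered, and $K_n(\cM^2_R)=K_n(\kappa)$, where $\kappa$ is the residue field of $R$. Let $\fp$ be a prime of height one containing $p$. The normalization $C$ of $R/\fp$ is finite over $R/\fp$, and it is a semi-local ring of a smooth $\bF_p$-algebra. Let $\kappa'$ be the residue field of a maximal ideal of $C$. The transfer $K_n(\kappa')\to K_n(C)$ is zero by \cite[\S 7, Theorem~5.11]{Qui73}, and the transfer $K_n(\kappa')_{\bQ}\to K_n(\kappa)_{\bQ}$ is surjective. Hence $K_n(\kappa)_{\bQ}\to G_n(R/\fp)_{\bQ}$ is zero, and (a) follows.

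\sn
Proof of (b): Put $V=\bZ_{(p)}(t_1,\ldots,t_N)$, and let $K$ be its fraction field. The Dedekind scheme $U=\Spec R[1/p]$ is a localization of the smooth curve $X_K$. It suffices to show that $K_n(\kappa(y))_{\bQ}\to K_n(U)_{\bQ}$ is zero for each closed point $y$ of $U$. The field $K'=\kappa(y)$ is finite over $K$, and $y$ lifts to a rational point $y'$ of $U'=U\otimes_KK'$. By the projection formula, our map sends $\alpha$ to the transfer from $U'$ of $\alpha\cdot[\cO_{y'}]$. So it suffices to show that $\Pic(U')$ is torsion.

Let $R'$ be the normalization of $R$ in $\cO(U')$. It is a finite $R$-algebra. The group $\Pic(U')$ is a quotient of $\Cl(R')$, and $\Cl(R')$ embeds into the product of the class groups of the strict henselizations of $R'$ at its maximal ideals. Let $B$ be one of these strict henselizations; we show that $\Cl(B)$ is torsion. We may assume that $B$ is not regular. Take a projective resolution of $\Spec R'$ which is an isomorphism outside the closed points \cite{Lip78}. Let $Y$ be its base change to $B$, and let $E\subset Y$ be the reduced exceptional curve.

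\begin{claim}
$H^1(E,\Lambda)=0$.
\end{claim}

\begin{proof}[\bf Proof of claim]
By proper base change and the normality of $Y$, we have
$$H^1(E,\Lambda(1))=H^1(Y,\Lambda(1))\subset H^1(B[1/p],\Lambda(1)).$$
Let $K''$ be the algebraic closure of $K$ in $B[1/p]$. It is a finite extension of the fraction field of $V^{sh}$. The spectrum of $B[1/p]\otimes_{K''}\overline K$ is a connected component of the Milnor fibre $\Spec(R^{sh}\otimes_{V^{sh}}\overline K)$. Nearby cycles commute with the extension $\bZ_{(p)}\to V$ \cite[3.7]{Del77}, so the first cohomology of this Milnor fibre is $\Psi^1$. We obtain a map $H^1(B[1/p],\Lambda(1))\to\Psi^1(1)$. Its kernel is $H^1(K'',\Lambda(1))$, which is the line spanned by the Kummer class of $p$. This class has non-zero residues along the divisor of $p$, so it does not extend to $Y$.

Hence $H^1(E,\Lambda(1))$ embeds into $\Psi^1(1)$, equivariantly for an open subgroup of the decomposition group of $V$. Since $x$ is of toric type, an open subgroup of the absolute Galois group of $\bF_p(t_1,\ldots,t_N)$ acts trivially on $H^1(E,\Lambda(1))$. But $E$ is a proper curve defined over a finite extension of this field. After spreading it out, $H^1(E,\Lambda(1))$ has Frobenius weights $\leq -1$. So it is zero.
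\end{proof}

\sn
By the claim, the smooth connected group $\Pic^0_E$ has no abelian part and no toric part. So it is killed by a power of $p$. Let $\cL$ be a line bundle on $Y$. The intersection form on the components of $E$ is negative definite. So after taking a power of $\cL$ and twisting by an exceptional divisor, we may assume that $\cL|_E\in\Pic^0(E)$. After taking a further power, $\cL|_E$ is trivial.

Choose an effective divisor $F$ with support $E$ such that $-F$ is ample, and choose $k_0\geq 1$ such that $H^1(F,\cO_F(-kF))=0$ for all $k\geq k_0$. The kernel of $\Pic(k_0F)\to\Pic(E)$ is an iterated extension of quotients of coherent cohomology groups on $E$, so it is killed by a power of $p$. Taking one more power, we may assume that $\cL$ has a generator on $k_0F$. This generator lifts successively to all $kF$, and $\cL$ is trivial by the theorem on formal functions. Since $\Cl(B)$ is the quotient of $\Pic(Y)$ by the exceptional divisors, it is torsion.
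\end{proof}

\begin{rem}
\label{rem:N=0}
If $N=0$, then $E$ is a curve over $\Fb$, and $\Pic^0(E)$ is torsion without any hypothesis on $x$. So the proof shows that in dimension two, $A$ itself always satisfies $\Gn$. This is why the variables $t_i$ are needed in Theorems~\ref{thm:classification} and \ref{thm:intro weight}.
\end{rem}

\begin{proof}[\bf Proof of Theorem~\ref{thm:classification}]
Condition $\mathrm{(1)}$ clearly implies $\mathrm{(2)}$, and $\mathrm{(2)}$ implies $\mathrm{(3)}$ by \ref{thm:weight} and \ref{cor:isolated}. Assume $\mathrm{(3)}$. If $A$ is unramified, then $\mathrm{(1)}$ follows from \ref{cor:GL}. In the case of an ordinary double point, it follows from \ref{cor:isolated} and \ref{thm:surface}.

Finally, assume that $\mathrm{(3)}$ does not hold, and take $N$ as in section~\ref{sec:weight}. By \ref{cor:isolated} and \ref{thm:weight}, each of the rings $R=A(t_1,\ldots,t_N)$ and $R=\hat A(t_1,\ldots,t_N)$ violates $\Gn$ for infinitely many $n$. The map in \ref{df:G}~(b) factors through $K_n(\cM^0_R)_{\bQ}$. So for each such $n$, the map $K_n(\cM^{q+1}_R)_{\bQ}\to K_n(\cM^q_R)_{\bQ}$ is non-zero for some $q$ with $0\leq q<\dim A$. One of these values of $q$ occurs infinitely often.
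\end{proof}

\end{document}
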